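\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{exe}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Hol}{Hol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Levi-flat hypersurfaces with a compact leaf in K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
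We study analytic Levi-flat hypersurfaces of compact K\"ahler surfaces that contain a compact leaf. We show that either all the leaves are compact, or they are the level sets of an Abelian integral defined on the whole surface. There is one exceptional situation, which does occur: the compact leaves have genus at least two, have hyperbolic holonomy, and do not separate the hypersurface. As a consequence we prove the conjecture of Canales that an analytic Levi-flat hypersurface diffeomorphic to a hyperbolic torus bundle is a fibration by elliptic curves. We also show that, in any compact complex surface, the holonomy of a compact leaf either has a hyperbolic element or consists of M\"obius transformations.
\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface $M$ of a complex surface $X$ is Levi-flat if it is foliated by holomorphic curves. This foliation is the CR foliation of $M$, and we denote it by $\cF$. We are concerned with compact, connected, real analytic hypersurfaces, and we call $M$ \emph{periodic} when all the leaves of $\cF$ are compact. Canales \cite{Canales} studied the chaotic ones, which have no transverse invariant measure. She proved that their complement is strongly pseudoconvex and, when $X$ is algebraic, that their foliation is algebraic and is never transversely affine. Our purpose is to describe hypersurfaces of the opposite kind, those which contain a compact leaf.

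\vspace{1em}

We begin with three families of foliations in which compact and non compact leaves coexist.

\vspace{1em}

\paragraph*{\textbf{Affine suspensions.}} A representation of the fundamental group of a curve in the real affine group defines a flat $\C\Proj^1$-bundle. Its $\R\Proj^1$-subbundle is Levi-flat, and the section at infinity is a compact leaf. For a group of translations or of homotheties, the foliation is given by one of the closed forms $d\zeta$, $d\zeta/\zeta$. For a non abelian group there is no such form.

\vspace{1em}

\paragraph*{\textbf{Turbulent hypersurfaces.}} Nemirovski\u{\i} \cite{Nemirovskii} found Levi-flat hypersurfaces with Stein complement in elliptic bundles. Their compact leaves are finitely many fibers, and the other leaves spiral towards them. The foliation is again given by a closed meromorphic form.

\vspace{1em}

\paragraph*{\textbf{Hyperbolic torus bundles.}} These are the torus bundles over the circle whose monodromy has no eigenvalue of modulus one. They occur as periodic Levi-flat hypersurfaces of algebraic surfaces, but never in surfaces of general type \cite{DD}. Canales proved that the CR foliation of an analytic Levi-flat hyperbolic torus bundle in an algebraic surface has a compact leaf, and she conjectured that it is periodic. Topology alone cannot decide this: Ghys constructed analytic foliations of these manifolds with both compact and non compact leaves \cite[Proposition 6.11]{Canales}.

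\vspace{1em}

Let us call $M$ \emph{Abelian} if $\cF$ is defined by a closed meromorphic 1-form on the whole of $X$, determined up to sign (Definition \ref{def:abelian}). Our main result, Theorem \ref{thm:main}, is that \textit{an analytic Levi-flat hypersurface with a compact leaf in a compact K\"ahler surface is periodic or Abelian, unless all its compact leaves have genus at least two, all of them have hyperbolic holonomy, and their complement is connected}. The non abelian affine suspensions show that the exception is needed. We make no assumption on the non compact leaves, and we do not assume that the foliation extends to $X$.

\vspace{1em}

In particular the dichotomy holds without exception as soon as $M$ contains an elliptic curve. We deduce Canales' conjecture, in a more general form (Theorem \ref{thm:sol}): \textit{if an analytic Levi-flat hypersurface of a compact K\"ahler surface is finitely covered by a hyperbolic torus bundle, then all its leaves are elliptic curves}.

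\vspace{1em}

The first ingredient is a Dirichlet problem on $X\setminus M$, with singular boundary data carried by the compact leaves. We show that its solution is pluriharmonic and constant along the leaves of the extended foliation. The integration by parts goes back to Grauert and Riemenschneider \cite{GR}, who used it for functions that are constant on the boundary; see also Napier and Ramachandran \cite{NR}. Here it needs no K\"ahler metric, and it gives a strong constraint on the dynamics (Theorem \ref{thm:unitary}): \textit{in any compact complex surface, if a compact leaf has no hyperbolic holonomy, then its holonomy group consists, in a suitable coordinate, of maps $w\mapsto\pm w/(1+aw)$}. So this group is virtually abelian, and it has neither higher order tangencies nor non trivial \'Ecalle--Voronin invariants.

The closest earlier results come from Ueda theory. Barrett \cite{Barrett}, and Koike and Ogawa \cite{KO}, obtained local obstructions to the realization of a compact leaf in a Levi-flat hypersurface. Neeman \cite{Neeman} found global restrictions on the Ueda type of a curve. Claudon, Loray, Pereira and Touzet \cite{CLPT} studied foliations that are already defined on a projective manifold and have a compact leaf with abelian or solvable holonomy. In our situation the extension of the foliation and the form of the holonomy are both conclusions.

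\vspace{1em}

The Dirichlet problem also settles the case where the compact leaves separate $M$. It gives nothing for a non separating leaf with hyperbolic holonomy, which is the difficult case of the conjecture. For elliptic leaves we then follow the scheme of Lins Neto \cite{LinsNeto}, Brunella \cite{Brunella-ample} and Canales, and extend $\cF$ to $X$ through a strongly pseudoconvex complement. The normal bundle has degree zero on a compact leaf, so the convexity cannot come from its curvature. We obtain it from the spiraling of the nearby leaves. The classification of foliations by McQuillan and Brunella then produces the closed form.

\vspace{1em}

This is not a classification of all Levi-flat hypersurfaces. We do not know whether those in the exceptional case are all transversely affine away from their compact leaves, and we prove nothing new about hypersurfaces without compact leaves.

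\section{Preliminaries}

In the whole text $X$ is a connected compact complex surface, and $M\subset X$ is a compact connected real analytic Levi-flat hypersurface, possibly one-sided. We put $d^c=i(\bar\partial-\partial)$.

\subsection{Compact leaves and their holonomy}

By a theorem of Cartan (see \cite{LinsNeto}), $M$ is covered by holomorphic charts $(z,w)\in\D\times\D$, with $w=x+iy$, in which $M=\{y=0\}$. We call them \emph{adapted}. On an overlap, one coordinate $w$ is a holomorphic function of the other, real on the real axis. The levels of $w$ define a non singular holomorphic foliation $\cG$ near $M$, which extends $\cF$.

The holonomy group $\Hol(C)$ of a leaf $C$ is a group of germs of analytic diffeomorphisms of $(\R,0)$. We say that $C$ has \emph{hyperbolic holonomy} if $|h'(0)|\neq1$ for some $h\in\Hol(C)$. The normal bundle of a compact leaf is flat, so $C^2=0$. We denote by $\cC$ the union of the compact leaves. The next two lemmas are classical.

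\begin{lem}\label{lem:haefliger}
If $M$ is not periodic, then it has finitely many compact leaves, and each of them has an infinite holonomy group.
\end{lem}

\begin{proof}
The set $\cC$ is closed by Haefliger's theorem, see \cite{CC}. Suppose that a compact leaf $C$ is a limit of other compact leaves. The increasing germs of $\Hol(C)$ then have fixed points accumulating at $0$. They are trivial by analyticity, so $\Hol(C)$ is finite. Together with Reeb stability, this shows that the union of the compact leaves with finite holonomy is open and closed. It is therefore empty, and the compact leaves are isolated.
\end{proof}

\begin{lem}\label{lem:integral}
Let $C$ be a compact leaf with infinite holonomy group. A meromorphic function on a connected neighbourhood of $C$ that is constant along the leaves of $\cG$ is constant. The same holds in finite covers of this neighbourhood.
\end{lem}

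\begin{proof}
A non constant meromorphic germ is of the form $c+w^k$, with $k\in\Z\setminus\{0\}$, in a suitable coordinate. It is invariant under only finitely many germs of diffeomorphisms.
\end{proof}

\subsection{Abelian Levi-flat hypersurfaces}

\begin{deff}\label{def:abelian}
We say that $M$ is \emph{Abelian} if there is a non zero meromorphic section of $\mathrm{Sym}^2\Omega^1_X$ on $X$ which, in adapted charts, is the square of a form $\alpha=a(w)\,dw$, where $a$ is meromorphic and real on the real axis.
\end{deff}

By analytic continuation, $\alpha$ is then a closed meromorphic 1-form on $X$ or on a ramified double cover of $X$. The leaves of $\cF$ are levels of its primitive.

\begin{lem}\label{lem:poles}
Suppose that $M$ is Abelian and not periodic. Then $\alpha$ has no zeros on $M$, and its poles on $M$ are exactly the compact leaves.
\end{lem}

\begin{proof}
The zeros and poles of $\alpha$ on $M$ form a closed union of leaves that meets each chart in a locally finite set of plaques. These leaves are compact. If $\alpha$ were holomorphic along a compact leaf $\{w=0\}$, then $(\int_0^w\alpha)^2$ would contradict Lemma \ref{lem:integral}.
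\end{proof}

\begin{exe}\label{exe:affine}
Let $\Sigma$ be a compact curve and let $\rho:\pi_1(\Sigma)\to\mathrm{Aff}^+(\R)$ be a non trivial representation. Put $X=\Sigma\ltimes_\rho\C\Proj^1$ and $M=\Sigma\ltimes_\rho\R\Proj^1$, and let $\zeta$ be the fiber coordinate.

If $\rho$ acts by translations, then $\alpha=d\zeta$ has a double pole on the unique compact leaf. If $\rho$ acts by homotheties, then $\alpha=d\zeta/\zeta$, and there are two compact leaves, which separate $M$.

If $\rho$ is not abelian, then $\Sigma$ has genus at least two. The unique compact leaf has hyperbolic holonomy and does not separate. Here $M$ is not Abelian, because increasing germs that preserve $\pm\alpha$ act by translations on its primitive, and so they commute.
\end{exe}

\begin{exe}\label{exe:dihedral}
Take an elliptic curve $\Sigma$ and a representation by homotheties. The involution $(z,\zeta)\mapsto(-z,-1/\zeta)$ of $X$ preserves $M$ and has no fixed point on it. In the resolution of the quotient we get a Levi-flat torus bundle with monodromy $-\mathrm{Id}$. It has a single compact leaf, which has hyperbolic holonomy and does not separate. The form $d\zeta/\zeta$ descends only up to sign.
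\end{exe}

\section{Pluriharmonic functions on the complement}\label{sec:dirichlet}

In this section we construct the form $\alpha$ when some compact leaf has no hyperbolic holonomy, and when the compact leaves separate $M$. The surface $X$ need not be K\"ahler.

\subsection{A Dirichlet problem}

Let $V$ be the compact surface with boundary obtained by cutting $X$ along $M$. Its interior is $X\setminus M$, and $\partial V\to M$ is a two-sheeted cover. An adapted chart $(z,w)$ gives two \emph{boundary charts} of $V$, with coordinates $(z,w)$ and $(z,-w)$. In a boundary chart $V$ is $\{\Im w\geq0\}$. The transverse changes of coordinates between boundary charts are increasing on the real axis.

\begin{prop}\label{prop:dirichlet}
Let $(U_j,(z_j,w_j))$ be finitely many boundary charts covering $\partial V$. Let $\Phi_j(w_j)$ be holomorphic functions on $\{\Im w_j>0\}$ with $|\Phi_j|=O((\Im w_j)^{-N})$ for some $N$. Suppose that each difference $\Im\Phi_j-\Im\Phi_l$ is smooth on $U_j\cap U_l$ up to $\partial V$, and vanishes on $\partial V$. Then there is a pluriharmonic function $u$ on $X\setminus M$ such that
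\[u=\Im\big(\Phi_j(w_j)+R_j(w_j)\big)\quad\text{on }U_j,\]
where $R_j$ is holomorphic across the real axis and real on it.
\end{prop}

\begin{proof}
Fix a hermitian form $\omega$ on $X$ and put $Lf=(dd^cf\wedge\omega)/\omega^2$. This operator is elliptic and has no term of order zero. Every component of $V$ has a boundary. Hence the Dirichlet problem for $L$ with smooth data has a unique solution, which is smooth on $V$.

Let $\chi_j$ be smooth functions with compact support in $U_j$ whose sum is $1$ near $\partial V$. Put $P_j=\Im\Phi_j$ and $P=\sum\chi_jP_j$. Then $P-P_j$ is smooth on $U_j$ and vanishes on $\partial V$. Since $P_j$ is pluriharmonic, $LP$ is smooth on $V$. Solve $Lv=-LP$ with $v=0$ on $\partial V$, and put
\[u=P+v,\qquad v_j=u-P_j,\qquad \gamma=dd^cu.\]
The function $v_j$ is smooth on $U_j$ and vanishes on $\partial V$. So $\gamma=dd^cv_j$ is smooth on $V$.

We claim that $\gamma=0$. As $\gamma\wedge\omega=0$, the form $\gamma\wedge\gamma$ is a negative constant multiple of $|\gamma|^2\omega^2$. It is enough to prove that its integral vanishes. Let $\delta$ be a smooth defining function of $\partial V$. We have $d^cP_j=-\Re(\Phi_j'\,dw_j)$, so Stokes' formula gives
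\begin{equation}\label{eq:stokes}
\int_{\{\delta\geq\epsilon\}}\gamma\wedge\gamma
=\sum_j\int_{\{\delta=\epsilon\}}\chi_j\,d^cv_j\wedge\gamma
-\sum_j\Re\int_{\{\delta=\epsilon\}}\Phi_j'\,\chi_j\,dw_j\wedge\gamma .
\end{equation}
The leaves of $\partial V$ are holomorphic curves on which $v_j=0$. Hence $d^cv_j$ and $\gamma$ vanish on these leaves, and so does $dw_j$. It follows that the 3-forms $d^cv_j\wedge\gamma$ and $dw_j\wedge\gamma$ pull back to zero on $\partial V$. In particular the first sum in \eqref{eq:stokes} tends to zero with $\epsilon$.

For the second sum we drop the index $j$. By the growth assumption, $\Phi'$ is the $m$-th derivative of a bounded holomorphic function $H$, for some $m$. Near the support of $\chi$, the level $\{\delta=\epsilon\}$ is a graph $y=Y_\epsilon(z,x)$ that depends smoothly on $\epsilon\geq0$, with $Y_0=0$. On this graph, in the coordinates $(z,x)$, we have
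\[\Phi'=D_\epsilon^mH,\qquad D_\epsilon=(1+i\,\partial_xY_\epsilon)^{-1}\partial_x .\]
Let $\psi_\epsilon(z,x)$ be the coefficient of the pull-back of $\chi\,dw\wedge\gamma$ to the graph. It has compact support, and it tends to $\psi_0=0$ with all its derivatives. After $m$ integrations by parts, our integral is that of $H\cdot({}^tD_\epsilon)^m\psi_\epsilon$, which tends to zero. This proves the claim.

Now $v_j$ is pluriharmonic. The holomorphic function $\partial v_j/\partial z_j$ has zero boundary values on $\partial V$, so it vanishes. Thus $v_j$ is a harmonic function of $w_j$ alone, equal to zero on the real axis. The reflection principle gives $v_j=\Im R_j$.
\end{proof}

The function $u$ has two germs along $M$, one from each side. The next lemma matches them.

\begin{lem}\label{lem:glue}
In Proposition \ref{prop:dirichlet}, suppose that $M$ is not periodic, and that every $\Phi_j'$ extends meromorphically across the real axis and is real on it. Suppose also that, in the two boundary charts over some point of a compact leaf, the forms $d\Phi_j$ have non zero polar parts that are equal or opposite. Then $M$ is Abelian, and $\alpha=\pm2i\,\partial u$ on $X\setminus M$.
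\end{lem}

\begin{proof}
Let $U$ be a thin tubular neighbourhood of $M$. Let $\hat U\to U$ be the double cover that extends $\partial V\to M$, and let $\iota$ be its involution. A collar of $\partial V$ in $V$ is identified with one side of $\partial V$ in $\hat U$. The form $\alpha=2i\,\partial u=d(\Phi_j+R_j)$ extends meromorphically from this side to $\hat U$. It has a pole on each component of $\hat U$, so it vanishes identically on none of them.

The quotient $\iota^*\alpha/\alpha$ is a meromorphic function that is constant along the leaves. It is locally constant by Lemmas \ref{lem:haefliger} and \ref{lem:integral}, and the polar parts show that it is $\pm1$. Hence $\alpha^2$ descends to $U$, and there it agrees with $(2i\,\partial u)^2$ on both sides of $M$.
\end{proof}

\subsection{Compact leaves without hyperbolic holonomy}

\begin{thm}\label{thm:unitary}
Let $X$ be a compact complex surface. Suppose that $M$ is not periodic and has a compact leaf $C$ without hyperbolic holonomy. Then $M$ is Abelian, and $C$ is its only compact leaf. In a suitable transverse coordinate along $C$ we have $\alpha=\pm dw/w^2$, and $\Hol(C)$ consists of maps $w\mapsto\pm w/(1+aw)$ with $a\in\R$.
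\end{thm}

\begin{proof}
The linear holonomy of $C$ takes its values in $\{\pm1\}$. So we can cover $C$ by adapted charts in which $C=\{w=0\}$ and whose transverse changes of coordinates have derivative $\pm1$ along $C$. We complete them by adapted charts whose closures are disjoint from $C$.

Put $\Phi_j=-1/w_j$ in the boundary charts of the first kind, and $\Phi_j=0$ in the others. Two boundary charts of the first kind satisfy $w_j=w_l+O(w_l^2)$ along $C$. Therefore $1/w_j-1/w_l$ is holomorphic across $C$, and it is real on $M$. Away from $C$, each $\Im\Phi_j$ is smooth and vanishes on $\partial V$. So Proposition \ref{prop:dirichlet} applies.

The two boundary charts over a point of $C$ give the forms $\pm dw/w^2$. By Lemma \ref{lem:glue}, $M$ is Abelian. The only pole of $\alpha$ is $C$, so $C$ is the only compact leaf by Lemma \ref{lem:poles}. Finally, $-1/(\Phi_j+R_j)$ is a real analytic transverse coordinate, in which $\alpha=\pm d(1/w)$. A germ $h$ that preserves $\pm\alpha$ satisfies $1/h(w)=\pm1/w+\mathrm{const}$.
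\end{proof}

\subsection{Compact leaves that separate}

\begin{thm}\label{thm:separating}
Let $X$ be a compact complex surface. Suppose that $M$ is not periodic and that $M\setminus\cC$ is disconnected. Then $M$ is Abelian, and along each compact leaf $\alpha=\pm c\,dw/w$ in a suitable transverse coordinate, for some $c>0$.
\end{thm}

\begin{proof}
Let $f$ be the indicator function of one component of $M\setminus\cC$. We take adapted charts that meet $\cC$ along $\{w=0\}$ or not at all. In a boundary chart, let $f_+$ and $f_-$ be the values of $f$ for $x>0$ and for $x<0$. Put
\[\Phi=if_++\frac{f_--f_+}{\pi}\log w,\qquad 0<\arg w<\pi .\]
The boundary values of $\Im\Phi$ are $f$. Along a compact leaf, $\Im\Phi_j-\Im\Phi_l$ is a constant multiple of $\arg(w_j/w_l)$, which is smooth and vanishes on $M$. So Proposition \ref{prop:dirichlet} applies.

Since $M$ is connected, $f_+\neq f_-$ along some compact leaf. There the two boundary charts give opposite non zero residues, and Lemma \ref{lem:glue} shows that $M$ is Abelian. The poles of $\alpha$ are simple. By Lemma \ref{lem:poles} there is one along each compact leaf, and a real change of coordinate puts $\alpha$ in the stated form.
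\end{proof}

\section{Geometry of the complement of a hypersurface with an elliptic leaf}\label{sec:convex}

In this section and the next we make the following assumption.

\smallskip
\noindent(E) \textit{The surface $X$ is K\"ahler, $M$ is not periodic, every compact leaf has hyperbolic holonomy, and some compact leaf has genus one.}
\smallskip

Our goal here is the following auxiliary result.

\begin{prop}\label{prop:convex}
Under assumption \textup{(E)}, the components of $X\setminus M$ are modifications of normal Stein surfaces.
\end{prop}

\subsection{The minimal sets}

We use a theorem of Dinh, Nguy\^en and Sibony \cite[\S2]{DNS}: \textit{on a compact K\"ahler surface, the cohomology class of a positive $dd^c$-closed $(1,1)$-current that is not closed and has zero Lelong numbers is nef and big}.

\begin{lem}\label{lem:minimal}
Every compact leaf has genus one, and every non compact leaf accumulates on $\cC$.
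\end{lem}

\begin{proof}
The compact leaves are disjoint and have self-intersection zero. By the Hodge index theorem their classes are proportional. The adjunction formula gives $K_X\cdot C=0$ for one of them, hence for all, and they all have genus one.

If the second assertion fails, then $\cF$ has an exceptional minimal set $\Lambda$. By Garnett's theorem \cite{Garnett}, $\Lambda$ supports a non zero positive $dd^c$-closed current $T$ directed by $\cF$. In a flow box, $T$ is an average of plaques weighted by positive harmonic functions.

This current charges no leaf. Indeed, its density on a charged leaf would be a positive integrable harmonic function. It would tend to zero at infinity by Harnack's inequality, against the maximum principle. So the Lelong numbers of $T$ vanish.

The current $T$ is not closed either. By Sacksteder's theorem (see \cite{CC}), $\Lambda$ contains a leaf with hyperbolic holonomy, and an invariant measure with support $\Lambda$ would have an atom on this leaf.

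Hence $\{T\}^2>0$. On the other hand $\{T\}\cdot C=0$ for a compact leaf $C$, since the supports are disjoint. As $C^2=0$ and the class of $C$ is not zero, this contradicts the Hodge index theorem.
\end{proof}

\subsection{A neighbourhood of an elliptic leaf}\label{sec:model}

Let $C$ be a compact leaf. The group $\Hol(C)$ is abelian and has a hyperbolic element, so it is linearizable by Koenigs' theorem. We cover $C=\{w=0\}$ by finitely many adapted charts with $w_j=\rho_{jl}w_l$, where $\rho_{jl}\in\R^*$. Then $dw/w$ is well defined near $C$. So is, away from $M$, the non negative function
\[\varphi=\log|w|-\log|y|.\]

Choose a hermitian metric on $\mathcal O(C)$ whose curvature restricts to zero on $C$. Put $t=-\log\|s\|$, where $s$ is the canonical section. In the charts, $t=-\log|w_j|+b_j(z,w)$, where $b_j$ is smooth and $b_j(\cdot,0)$ is harmonic. Since $b_j-b_l=\log|\rho_{jl}|$, the forms $\partial b_j|_C$ glue to a holomorphic 1-form $\vartheta$ on $C$. It is not zero, because the holonomy is hyperbolic. As $C$ is elliptic, $\vartheta$ has no zeros.

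We measure forms with the metric $\omega_*=i\,dz\wedge d\bar z+i|w|^{-2}dw\wedge d\bar w$. Since $|w|$ is comparable to $e^{-t}$, we get
\begin{equation}\label{eq:model}
\partial t=\vartheta-\frac{dw}{2w}+O(e^{-t}),\qquad dd^ct=O(e^{-t}),\qquad
dd^c\varphi=\frac{i\,dw\wedge d\bar w}{2y^2}\geq\frac{i\,dw\wedge d\bar w}{2|w|^2}.
\end{equation}
We do this near every compact leaf.

For $t_0$ large, put $\tau=(t-t_0)^4$ on $\{t\geq t_0\}$ and $\tau=0$ elsewhere on $X\setminus\cC$. Where $t>t_0$ we have
\[dd^c\tau=4(t-t_0)^2\big(3\,dt\wedge d^ct+(t-t_0)\,dd^ct\big),\]
and $(t-t_0)e^{-t}\leq e^{-t_0}$. Let $\Delta$ be the Laplacian along the leaves of $\cF$ for a fixed hermitian metric. By \eqref{eq:model} we can fix $t_0$ so that
\begin{equation}\label{eq:tau}
\Delta\tau\geq0\ \text{ on }M\setminus\cC,\qquad\Delta\tau>0\ \text{ where }t>t_0 .
\end{equation}

\subsection{A strictly plurisubharmonic exhaustion}

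Let $K=M\setminus\{t>t_0+1\}$. It is a compact subset of $M\setminus\cC$.

\begin{lem}\label{lem:bump}
There is a smooth function $g$ with compact support in $X\setminus\cC$ such that $\Delta g>0$ on $K$.
\end{lem}

\begin{proof}
Let $p\in K$. By Lemma \ref{lem:minimal}, its leaf contains a point $q\notin K$. Embed the closed unit disc smoothly in this leaf, with center $q$ and with $p$ in the interior. Thicken it to a foliated product $\overline\D\times I\subset M\setminus\cC$. We can assume that $\{|\xi|\leq r\}\times I$ is disjoint from $K$ for some $r>0$, where $\xi$ is the coordinate on the disc.

For $k$ large, the function $\exp(-k/(1-|\xi|^2))$ has positive Laplacian on $\{r\leq|\xi|<1\}\times I$. Multiply it by a non negative bump function on $I$. The result $g_p$ is smooth on $M$ and satisfies $\Delta g_p\geq0$ on $K$ and $\Delta g_p(p)>0$. A finite sum of such functions, extended to $X$, has the required property.
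\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Using a partition of unity, extend $\varphi$ from $\{t\geq t_0\}$ to a smooth function on $X\setminus M$ such that $\varphi+\log|y|$ is smooth across $M\setminus\cC$ in every adapted chart. The function $\kappa=\Delta(\varphi+\log|y|)$ is well defined on $M\setminus\cC$, and it vanishes where $t>t_0$. Put
\[\Psi=\varphi+Bg+A\tau .\]
We first choose $B$ so that $\kappa+B\Delta g>0$ on $K$. Since $g$ has compact support, \eqref{eq:tau} then allows us to choose $A\geq1$ so that
\begin{equation}\label{eq:positive}
\kappa+B\Delta g+A\Delta\tau>0\quad\text{on }M\setminus\cC .
\end{equation}

Where $t$ is large we have $g=0$, and \eqref{eq:model} gives
\[dd^c\Psi\geq\frac{i\,dw\wedge d\bar w}{2|w|^2}+dt\wedge d^ct-O(t^3e^{-t})\,\omega_* .\]
The first two terms dominate a fixed positive multiple of $\omega_*$, because $\vartheta$ has no zeros. So $\Psi$ is strictly plurisubharmonic on $\{t>t_1\}\setminus M$ for some $t_1$.

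Near a point of the compact set $M\setminus\{t>t_1\}$, the form $dd^c\Psi$ is the sum of $i\,dw\wedge d\bar w/(2y^2)$ and of a continuous form. The latter is positive along the leaves by \eqref{eq:positive}. So $dd^c\Psi>0$ for $y\neq0$ small.

Finally, $\Psi$ tends to $+\infty$ at $M$. It is thus an exhaustion of $X\setminus M$ that is strictly plurisubharmonic outside a compact set, and Grauert's theorem \cite{Grauert} concludes.
\end{proof}

\section{Extension of the foliation and of its closed form}\label{sec:extension}

In this section we prove the following result.

\begin{thm}\label{thm:elliptic}
Under assumption \textup{(E)}, $M$ is Abelian, and along each compact leaf $\alpha=\pm c\,dw/w$ for some $c>0$.
\end{thm}

We first extend $\cG$ to $X$. We then find an invariant differential of some degree, and we take a root of its modulus.

\subsection{Extension to the surface}

We use the Hartogs theorem of Merker and Porten \cite[Theorem 2.2]{MP} in the following form: \textit{if $Y$ is a connected normal Stein surface and $K'\subset Y$ is a compact set with connected complement, then meromorphic functions on $Y\setminus K'$ extend to $Y$}. The next lemma is the analogue of \cite[Theorem 5.1]{Canales}.

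\begin{lem}\label{lem:hartogs}
The foliation $\cG$ extends to a singular holomorphic foliation of $X$. Every meromorphic section of $\mathrm{Sym}^2\Omega^1_X$ defined near $M$ extends to $X$.
\end{lem}

\begin{proof}
Let $\Omega$ be a component of $X\setminus M$. By Proposition \ref{prop:convex} its Remmert reduction is a normal Stein surface, which has one end. So meromorphic functions extend from a collar of $\partial\Omega$ to $\Omega$. There are holomorphic functions $f_1,f_2$ on $\Omega$ with $df_1\wedge df_2\not\equiv0$. In the meromorphic coframe $(df_1,df_2)$, a foliation is given by its slope and a symmetric differential by its coefficients. We extend these functions.
\end{proof}

We keep the name $\cG$ for the extended foliation, and we denote its canonical bundle by $K_\cG$. It has no singular point on $M$. For a compact leaf $C$ we have $K_\cG|_C=K_C$, hence
\begin{equation}\label{eq:canonical}
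K_\cG\cdot C=0 .
\end{equation}

\subsection{An invariant differential}

We need the birational classification of foliations \cite{McQuillan,Brunella-poincare,Brunella-book}. \textit{Let $\cG$ be a foliation with reduced singularities on a projective surface, such that the Iitaka dimension of $K_\cG$ is at most zero. Then $\cG$ is birational to a rational fibration or to a Hilbert modular foliation, or else its pull-back by some generically finite dominant rational map is generated by a global holomorphic vector field on a smooth projective surface.}

\begin{prop}\label{prop:differential}
For some $m\geq1$ there is a non zero meromorphic section $Q$ of $\mathrm{Sym}^m\Omega^1_X$, defined near $M$, which has the form $a(w)\,dw^m$ in adapted charts.
\end{prop}

\begin{proof}
Fix a compact leaf $C$. By Lemma \ref{lem:integral}, $\cG$ has no non constant meromorphic first integral.

\smallskip
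\emph{Case 1: $C$ is the support of a fiber of an elliptic fibration $\pi:X\to S$.} A general fiber $E$ is not invariant. The number of its tangencies with $\cG$ is $K_\cG\cdot E+E^2$, see \cite[Chapter 2]{Brunella-book}. This number is zero by \eqref{eq:canonical}. So, over the complement $S^*$ of a finite set, the fibers are smooth and transverse to $\cG$, and $\cG$ trivializes $\pi$ locally.

A non zero holomorphic 1-form on one fiber then spreads to a closed 1-form $\beta$ on $\pi^{-1}(S^*)$ that defines $\cG$. Its monodromy comes from automorphisms of an elliptic curve, so $Q=\beta^{12}$ is single valued. We check that $Q$ extends near $M$.

Every compact leaf $C'$ satisfies $C'\cdot E=C'^2=0$, so it is the support of a fiber. Near $C'$, the form $dw/w$ of Section \ref{sec:model} is closed and defines $\cG$. In a local trivialization it is the pull-back of a holomorphic form on the fiber. Hence $Q$ is a constant multiple of $(dw/w)^{12}$ near $C'$.

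A leaf of $\cF$ that lies in a compact curve is compact. So near a point of $M\setminus\cC$, each plaque of $\cG$ meets the special fibers in a discrete set. Off these fibers $Q=a\,dw^{12}$, with $a$ holomorphic and constant on the plaques. Thus $a$ is a holomorphic function of $w$, and $Q$ extends.

\smallskip
\emph{Case 2: $X$ is not projective.} We use the classification of K\"ahler surfaces \cite{BHPV}. If the algebraic dimension were zero, the minimal model would be a torus or a K3 surface. The image of $C$ would have non negative self-intersection and would move, which is impossible on such a surface. So the algebraic dimension is one. Then $X$ has an elliptic fibration whose fibers contain all its curves. Since $C^2=0$, we are in Case 1.

\smallskip
\emph{Case 3: $X$ is projective.} By Seidenberg's theorem, after blowing up points outside $M$, the singularities of $\cG$ are reduced.

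Suppose first that some linear system $|kK_\cG|$ has a non trivial moving part $D$. As $C$ is nef, \eqref{eq:canonical} gives $D\cdot C=0$. Since $D^2\geq0$, the Hodge index theorem shows that $D$ is numerically proportional to $C$. So $|D|$ has no base points and defines a fibration, of which $C$ supports a fiber. This fibration is elliptic because $K_X\cdot C=0$, and we are in Case 1.

Otherwise the classification recalled above applies. The foliation is not a fibration. It is not a Hilbert modular foliation either, since the invariant curves of these are rational. So a generically finite pull-back of $\cG$ is generated by a global vector field $\xi$.

This pull-back has no non constant rational first integral, because the coefficients of its minimal polynomial over $\C(X)$ would be first integrals of $\cG$. By Rosenlicht's theorem, the Zariski closure of the flow of $\xi$ has a dense orbit. This closure is a commutative group, so there is a vector field $\xi'$ that commutes with $\xi$ and is generically independent of it. The rational form $\beta$ with $\beta(\xi)=0$ and $\beta(\xi')=1$ is closed.

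Pull $\beta$ back to a Galois cover of $X$. The quotient of two of its conjugates is a first integral, hence a constant. Therefore a power $Q=\beta^m$ descends to $X$. It has the required form because $\beta$ is closed and defines $\cG$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Let $Q=a(w)\,dw^m$ be given by Proposition \ref{prop:differential}. As in Lemma \ref{lem:poles}, its zeros and poles on $M$ lie in $\cC$. So the expression $|a(x)|^{2/m}dx^2$ is analytic and positive on $M\setminus\cC$, and it does not depend on the adapted chart. It extends holomorphically to a neighbourhood of $M\setminus\cC$.

Near a compact leaf, in the linear coordinates of Section \ref{sec:model}, Lemma \ref{lem:integral} gives $Q=c_0(dw/w)^m$ with $c_0\neq0$. There our expression equals $|c_0|^{2/m}(dw/w)^2$, on both sides of the leaf. We have thus obtained a meromorphic section of $\mathrm{Sym}^2\Omega^1_X$ near $M$, of the form required in Definition \ref{def:abelian}. It extends to $X$ by Lemma \ref{lem:hartogs}.
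\end{proof}

\section{Levi-flat hypersurfaces with a compact leaf}

We now collect the preceding results and apply them to torus bundles.

\subsection{The structure theorem}

\begin{thm}\label{thm:main}
Let $X$ be a compact K\"ahler surface, and let $M\subset X$ be a compact connected real analytic Levi-flat hypersurface with a compact leaf. Then at least one of the following holds.
\begin{enumerate}
\item $M$ is periodic.
\item $M$ is Abelian and has finitely many compact leaves. They are the poles of $\alpha$ on $M$, and $\alpha$ has no zeros on $M$. In suitable transverse coordinates, either there is a single compact leaf and $\alpha=\pm dw/w^2$ along it, or $\alpha=\pm c_C\,dw/w$ along each compact leaf $C$, with $c_C>0$.
\item Every compact leaf has genus at least two and has hyperbolic holonomy, and the complement of the compact leaves in $M$ is connected.
\end{enumerate}
\end{thm}

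\begin{proof}
Suppose that $M$ is not periodic. By Lemma \ref{lem:haefliger} there are finitely many compact leaves, and none of them is rational. If one of them has no hyperbolic holonomy, we apply Theorem \ref{thm:unitary}. If they separate $M$, we apply Theorem \ref{thm:separating}. If they all have hyperbolic holonomy and one of them has genus one, we apply Theorem \ref{thm:elliptic}. In these three situations Lemma \ref{lem:poles} completes the proof of (2). The remaining situation is (3).
\end{proof}

\subsection{Hyperbolic torus bundles}

\begin{thm}\label{thm:sol}
Let $X$ be a compact K\"ahler surface, and let $M\subset X$ be a real analytic Levi-flat hypersurface that is finitely covered by a hyperbolic torus bundle. Then all the leaves of $M$ are elliptic curves. If $M$ is itself a hyperbolic torus bundle, they are the fibers of a fibration over the circle.
\end{thm}

\begin{proof}
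Finite covers of hyperbolic torus bundles are again hyperbolic torus bundles. Choose a finite regular cover $M'\to M$ with $\pi_1(M')=\Z^2\rtimes_A\Z$, where $\det A=1$ and $\operatorname{tr}A>2$. The lifted foliation $\cF'$ is transversely orientable. No non zero power of $A$ has the eigenvalue $1$. Hence every subgroup isomorphic to $\Z^2$ lies in the fiber group, and every homomorphism $\pi_1(M')\to\C$ vanishes on the fiber group.

\smallskip
\emph{There is a compact leaf.} This step is due to Canales when $M$ is a torus bundle in an algebraic surface \cite[Theorem 6.10]{Canales}. Suppose that there is no compact leaf. By the theorem of Ghys and Sergiescu \cite{GS}, $\cF'$ is analytically conjugate to the suspension of the stable or unstable foliation of $A$. So it is transversely affine, it has hyperbolic holonomy, and it has no transverse invariant measure.

Two analytic transverse affine structures differ by an analytic transverse 1-form that is invariant by holonomy. Such a form vanishes near a hyperbolic fixed point, hence everywhere. So the affine structure is unique and descends to $M$.

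Since $\cF$ has no transverse invariant measure, $X\setminus M$ is strongly pseudoconvex \cite[Theorem 4.1]{Canales}. But Adachi and Biard \cite[Theorem 1]{AB} proved that an analytic Levi-flat hypersurface with strongly pseudoconvex complement in a compact K\"ahler surface is never transversely affine. This is a contradiction.

\smallskip
\emph{The compact leaves are elliptic.} A compact leaf $C'$ of $\cF'$ is not null-homologous in $M'$, since the K\"ahler form has positive integral on it. So $\cF'$ has no Reeb component, and $C'$ is not a sphere because $M'$ is aspherical. By Novikov's theorem (see \cite{CC}), $\pi_1(C')$ injects into the solvable group $\pi_1(M')$. Therefore $C'$ is a torus, and $\pi_1(C')$ lies in the fiber group.

\smallskip
\emph{All the leaves are compact.} Otherwise, case (2) of Theorem \ref{thm:main} holds. Let $U'$ be the cover of a thin tubular neighbourhood of $M$ that extends $M'\to M$. After passing to a further finite cover, $\alpha$ is single valued on $U'$.

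Let $U'_+$ be one side of $M'$ in $U'$. It has the homotopy type of $M'$, and $\alpha$ is closed and holomorphic on it. The periods of $\alpha$ thus define a homomorphism $\pi_1(M')\to\C$. This homomorphism vanishes on $\pi_1(C')$ for every compact leaf $C'$.

On a transverse half-disc at a point of $C'$, the form $\alpha$ has a primitive $\zeta$ that is a non zero multiple of $1/w$ or of $\log w$. In both cases $\zeta$ is injective. Take a loop in $C'$ with holonomy $h$. Lift it to a nearby leaf in $U'_+$, starting at $w$, and close it up in the half-disc. The period of the resulting loop is $\zeta(w)-\zeta(h(w))$. It is zero, so $h$ is the identity. Hence $C'$ has trivial holonomy, and its image in $M$ has finite holonomy. This contradicts Lemma \ref{lem:haefliger}.

\smallskip
Finally, suppose that $M$ is a hyperbolic torus bundle. Its leaf space is a circle or an interval with two mirror points. The natural surjection $\pi_1(M)\to\Z$ vanishes on the fundamental groups of the leaves, so it factors through the orbifold fundamental group of the leaf space. The infinite dihedral group does not surject onto $\Z$. Hence the leaf space is a circle, and $\cF$ is a fibration.
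\end{proof}

In particular, none of Ghys' non periodic foliations is the CR foliation of an analytic hypersurface in a compact K\"ahler surface. Example \ref{exe:dihedral} shows that it would not be enough to assume that $1$ is not an eigenvalue of the monodromy.

\end{document}
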